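\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\s}{\mathfrak s}
\newcommand{\bk}{\mathbf k}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}{Definition}

\title{Local mobiles and Brownian limits\\ for maps on nonorientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bettinelli encoded the pointed maps of an arbitrary surface by mobiles whose labels obey global constraints. We give an encoding, for all face degrees, in which the labels only obey the local rule of Bouttier, Di~Francesco and Guitter. We then study bipartite maps with a prescribed degree sequence and no macroscopic face, on any closed surface. We find their asymptotic number and prove that they converge to a random metric space that depends only on the surface and is homeomorphic to it. This constructs the nonorientable Brownian surfaces and shows that all closed Brownian surfaces are universal.
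\end{abstract}

\section{Introduction}

\subsection{Motivation}

The bijection of Bouttier, Di~Francesco and Guitter~\cite{BDG} encodes a pointed planar map by a \emph{mobile}, a tree whose labels record the distances to the distinguished vertex. It extends to orientable surfaces~\cite{CMS,Cha}, trees being replaced by one-face maps. Its usefulness comes from the fact that the constraints on the labels are local, so that the labels behave as random walks. Such encodings are behind the convergence of planar maps to the Brownian sphere~\cite{LG13,Mie}. Marzouk~\cite{Mar22} extended this convergence to all bipartite degree sequences without a macroscopic face. Bettinelli and Miermont~\cite{BM} proved its analog for quadrangulations of every orientable surface.

On nonorientable surfaces, Chapuy and Do{\l}\k{e}ga~\cite{CD} found a bijection for bipartite quadrangulations, and Bettinelli~\cite{Bet} found one for all maps. Outside the cases of quadrangulations and triangulations, the constraints on the labels in~\cite{Bet} are global, and they are left there as an obstacle to enumeration. The later blossoming bijection of Do{\l}\k{e}ga and Lepoutre~\cite{DL} also allows arbitrary even degrees, but its enumerative applications concern quadrangulations. By generating functions, Gao~\cite{Gao} had studied maps whose degrees lie in a fixed finite set.

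Concerning distances, the convergence of the radius and profile of nonorientable quadrangulations is proved in~\cite{CD}. Their convergence as metric spaces is announced there as future work; we know of no published proof. Nor do we know of a scaling limit for general degree sequences on any closed surface other than the sphere.

\subsection{First definitions}

We fix a closed connected surface~$\cS$, orientable or not, with Euler characteristic $2-2h$, and we set $c=2h$. A \emph{map} of~$\cS$ is a cellular embedding of a finite graph, up to homeomorphism. It is \emph{rooted} if an oriented corner is distinguished, \emph{pointed} if a vertex~$v^\bullet$ is distinguished, and \emph{unicellular} if it has one face. We also view maps as ribbon graphs, in which edges may be twisted. A unicellular map of~$\cS$ has cyclomatic number~$c$.

A \emph{labeled polygon} is an oriented polygon whose corners carry integers varying by at most~$1$ along each side. A side is \emph{flat} if its two labels are equal and \emph{sloped} otherwise. Its \emph{level} is the larger of its labels. A \emph{gluing} of a finite family~$\Pi$ of distinguishable labeled polygons is a pairwise identification of the sides that respects the labels. It produces a possibly disconnected map with labeled vertices.

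A \emph{local minimum} of a gluing is a vertex having no neighbor with smaller label. If there is only one, then the gluing is connected and the labels are the distances to this vertex, up to an additive constant. We then regard the gluing as a pointed map. Every pointed map arises in this way from its faces.

\subsection{Aim of the paper}

Our encoding objects are the \emph{locally labeled mobiles} (Definition~\ref{defmob}). They are ribbon graphs with labeled white vertices and one oriented green vertex per polygon, subject only to the rule of~\cite{BDG} around each green vertex. The encoding depends on one sign for each \emph{arc} of~$\Pi$; the arcs correspond to the descending sides. A connected mobile is \emph{regular} if it avoids certain coincidences at the points where its cycles branch (Definition~\ref{defreg}).

\begin{thm}\label{bij}
Let $\Pi$ be a finite family of labeled polygons and let $A$ be the set of its arcs.
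\begin{enumerate}[label=(\roman*)]
\item For each $\xi\in\{+,-\}^A$, the mapping $\Phi_\xi$ of Section~\ref{secbij} is a bijection from the gluings of~$\Pi$ onto the locally labeled mobiles on~$\Pi$. The vertices that are not local minima become the white vertices and keep their labels.
\item A gluing $\m$ is a pointed map of~$\cS$ if and only if $\Phi_\xi(\m)$ becomes a unicellular map of~$\cS$ after the reordering around green vertices described in Lemma~\ref{drawn}.
\item There is an explicit bijection between the pairs $(\m,\xi)$, where $\m$ is a pointed map of~$\cS$ and $\Phi_\xi(\m)$ is regular, and the pairs $(\fu',\eta)$, where $\fu'$ is a regular locally labeled mobile that is unicellular on~$\cS$ and $\eta\in\{+,-\}^A$. The mobiles $\fu'$ and $\Phi_\xi(\m)$ have the same labeled graph.
\end{enumerate}
\end{thm}

Regularity is automatic for triangulations and bipartite quadrangulations, which are the two local cases of~\cite{Bet}. It is also automatic on the sphere and the projective plane, whatever the degrees. On the other surfaces, it cannot be dropped.

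\begin{prop}\label{sharp}
The pointed maps of~$\cS$ glued from~$\Pi$ and the locally labeled mobiles on~$\Pi$ that are unicellular on~$\cS$ are equinumerous for every~$\Pi$ if and only if $h\le 1/2$.
\end{prop}

However, irregular mobiles are asymptotically negligible in the following setting. For each~$n$, let $\bk=(k_1,\dots,k_n)$ be a sequence of integers $k_i\ge2$, which may all depend on~$n$. Let $\cB_\cS(\bk)$ be the set of rooted bipartite maps of~$\cS$ whose face degrees are $2k_1,\dots,2k_n$. We set
\[
N=\sum_i(k_i-1),\qquad E=N+n,\qquad \sigma^2=\sum_ik_i(k_i-1),\qquad \Delta=\max_ik_i,\qquad a=\sqrt{2\sigma/3},
\]
and we let $n_j$ be the number of $k_i$ equal to~$j$. Our only assumption is that, as $n\to\infty$,
\begin{equation}\label{H}
\Delta/\sigma\longrightarrow0.
\end{equation}
Recall from~\cite{BC} that the number of rooted maps of~$\cS$ with $n$ edges, or equivalently of rooted bipartite quadrangulations with $n$ faces, is asymptotic to $t_\cS\,n^{5(h-1)/2}12^n$, where $t_\cS>0$.

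\begin{thm}\label{enum}
Under~\eqref{H},
\[
|\cB_\cS(\bk)|\sim\frac{\sqrt\pi}{2}\,t_\cS\,\Big(N\,(\sigma^2/2)^{1/4}\Big)^{2h}\;\frac{2\,E!}{(N+2)!}\prod_{j\ge2}\frac1{n_j!}\binom{2j-1}{j}^{n_j}.
\]
\end{thm}

\begin{thm}\label{limit}
There is a random compact metric measure space $\mathbf X_\cS$, whose law depends only on~$\cS$, with the following property. Under~\eqref{H}, the vertex set of a uniform element of $\cB_\cS(\bk)$, with the graph metric divided by~$a$ and the uniform probability measure, converges in distribution to $\mathbf X_\cS$ for the Gromov--Hausdorff--Prokhorov topology. Almost surely, $\mathbf X_\cS$ is homeomorphic to~$\cS$ and has Hausdorff dimension~$4$.
\end{thm}

These theorems cover, for instance, bipartite $2p$-angulations with $p\ge2$ depending arbitrarily on~$n$. If $\cS$ is orientable, then $\mathbf X_\cS$ is the Brownian surface of~\cite{BM}, since quadrangulations are included. On the sphere, the convergence is that of~\cite{Mar22}, where~\eqref{H} is shown to be necessary. Theorem~\ref{bij} holds for all maps, but we do not prove asymptotic results for nonbipartite maps or for surfaces with a boundary.

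\medskip
Several ideas come from earlier work. Level loops and the mobile drawn in Section~\ref{secdrawn} are those of~\cite{Bet}. Allowing several local minima is familiar in the orientable case; see~\cite{BFG}. What we add is to describe the mobile level by level, in coordinates that are free of constraints. The enumeration combines the schemes of~\cite{CMS} with the birthday problem, whose link with random trees is developed in~\cite{CP}. The use of sampled points to control labels after reordering a tree is inspired by~\cite{AA}. Cutting along geodesics is the method of~\cite{LG13,BM}, the rerooting argument is that of~\cite{LG13,BJM}, and the topology is identified as in~\cite{LGP}.

Section~\ref{secmob} defines the encoding objects, and Section~\ref{secbij} proves Theorem~\ref{bij} and Proposition~\ref{sharp}. Theorem~\ref{enum} is proved in Section~\ref{secenum}. Sections~\ref{seclab} and~\ref{secmaps} deal with the convergence of the labels and of the maps. The letter~$C$ denotes constants that may change from line to line.

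\section{Locally labeled mobiles}\label{secmob}

\subsection{The local rule}

An \emph{arc} at level~$i$ of a labeled polygon is a portion of its boundary that starts with a side going from~$i$ to $i-1$ and ends with the next side going from $i-1$ to~$i$. These are the \emph{first} and \emph{last} sides of the arc. Two arcs are either nested or without a common side. Every sloped side is the first or last side of exactly one arc. The arcs thus define a perfect matching~$\lambda_i$ of the set~$X_i$ of sloped sides of~$\Pi$ at level~$i$. We view matchings as involutions.

The \emph{legs} of a polygon are its arcs and its flat sides, cyclically ordered by the positions of their first sides. They obey the rule of~\cite{BDG}:
\begin{quote}
a leg that follows an arc at level~$i$ has level at least $i-1$, and a leg that follows a flat side at level~$i$ has level at least~$i$.
\end{quote}
Conversely, a cyclic sequence obeying this rule comes from exactly one polygon, which is obtained by inserting the ascending sides.

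\begin{defi}[Locally labeled mobile]\label{defmob}
A \emph{locally labeled mobile} on~$\Pi$ is a possibly disconnected ribbon graph, without isolated vertices, such that:
\begin{itemize}
\item each polygon is represented by an oriented green vertex, whose half-edges are its legs in their cyclic order;
\item the other vertices are white and carry integer labels;
\item each edge either joins an arc at some level~$i$ to a white vertex labeled~$i$, or joins two flat sides at the same level.
\end{itemize}
\end{defi}

We will simply say \emph{mobile}. The edges of the second kind amount to a label-preserving identification~$\varphi$ of the flat sides in pairs. The edge of an arc has two \emph{banks}. We name the bank that lies ahead, in the orientation of the green vertex, after the first side of the arc, and the other bank after its last side. The corners of the white vertices labeled~$i$ then form a perfect matching~$\omega_i$ of~$X_i$, and these vertices are the cycles of $\lambda_i\cup\omega_i$. Hence a mobile on~$\Pi$ is the same thing as an \emph{arbitrary} family $(\varphi,(\omega_i)_i)$.

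\subsection{Cores and regularity}

Consider a connected mobile in which $q\ge0$ white vertices $w_1,\dots,w_q$, not necessarily distinct, are marked. Its \emph{core} is what remains after repeatedly deleting the unmarked leaves. The mobile is obtained by grafting trees on the core, which changes neither the surface nor the number of faces.

\begin{defi}[Regular mobile]\label{defreg}
An arc of the core is \emph{critical} if, among the other legs of its polygon that belong to the core, at least one is nested in it and at least one is not. The mobile is \emph{regular} if its critical arcs have distinct levels and all belong to green vertices of degree~$3$ in the core.
\end{defi}

These notions only depend on~$\Pi$ and on the marked graph, not on the ribbon structure. A vertex of degree~$3$ in the core has at most one critical arc, because arcs that overlap are nested. Theorem~\ref{bij} is stated with $q=0$; we prove it with any number of marks.

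\section{The bijection}\label{secbij}

\subsection{Mapping from gluings to mobiles}

A gluing~$\m$ of~$\Pi$ consists of an identification~$\varphi$ of the flat sides and of a perfect matching~$\mu_i$ of each~$X_i$. We fix a total order on~$A$ and signs $\xi\in\{+,-\}^A$.

\paragraph{Step 1. Sectors.}
Consider a vertex labeled~$i$ that is not a local minimum. Its \emph{downward} edges, those leading to label $i-1$, cut its neighborhood into \emph{sectors}. Each sector is bounded by two elements of~$X_i$, and this defines a perfect matching~$\nu_i$ of~$X_i$. The vertices under consideration are the cycles of $\nu_i\cup\mu_i$. Inside a sector, there are only flat edges and edges at level $i+1$. Therefore \emph{$\nu_i$ is determined by $\varphi$ and $\mu_{i+1}$}.

\paragraph{Step 2. Orienting the level loops.}
The cycles of $\lambda_i\cup\nu_i$ are the \emph{level loops} at level~$i$. Along each of them, we declare every other side to be a \emph{head}, so that each arc and each sector has exactly one head. There are two ways to do so. We decide that the head of the smallest arc of the loop is its first side if and only if the product of the signs of the arcs of the loop is~$+$.

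\paragraph{Step 3. Transporting the matchings.}
Let $\theta_i$ be the permutation of~$X_i$ that fixes every head~$x$ and sends $\lambda_i(x)$ to $\nu_i(x)$. It satisfies $\theta_i^{-1}\nu_i\theta_i=\lambda_i$. We set
\[
\omega_i=\theta_i^{-1}\mu_i\theta_i\qquad\text{and}\qquad\Phi_\xi(\m)=(\varphi,(\omega_i)_i).
\]

\subsection{Drawing the mobile on the surface}\label{secdrawn}

Put a green vertex inside each polygon. For each arc, join it to the corner at the top of the head of this arc. Also join the green vertices across every flat edge. We call the resulting embedded graph~$\hat\fu$ the \emph{drawn mobile}. Each sector contains exactly one of its edges. Consequently, its white vertices are the vertices of~$\m$ that are not local minima, and each of its white corners contains exactly one downward edge of~$\m$.

\begin{lem}\label{drawn}
The ribbon graph $\hat\fu$ is obtained from $\Phi_\xi(\m)$ as follows: each arc whose head is its last side is moved around its green vertex, without twisting, just past the legs nested in it. Each component of the complement of~$\hat\fu$ is a disk containing exactly one local minimum.
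\end{lem}

\begin{proof}
Around a green vertex of~$\hat\fu$, an arc sits at the position of its head instead of that of its first side. This gives the announced cyclic order. If an arc has head~$x$, then its bank named~$x$ faces the side~$x$, and its other bank faces the other end $\nu_i(x)$ of the sector. Thus every bank~$y$ faces the side $\theta_i(y)$. Two banks form a white corner exactly when the sides they face are glued together, so the white corners of~$\hat\fu$ are given by~$\omega_i$.

Take a component of the complement, and a vertex~$v$ of~$\m$ with smallest label in its closure. If $v$ were not a local minimum, the component would contain a corner of~$\hat\fu$ at~$v$, hence a downward edge from~$v$, which is impossible. So each component contains a local minimum.

Let $r$ be the number of local minima. The graphs $\hat\fu$ and~$\m$ have the same number of edges, and $\hat\fu$ has one vertex for each face or vertex of~$\m$ other than the local minima. The Euler characteristics of the components therefore add up to~$r$. There are at most $r$ components, and each has characteristic at most~$1$, with equality only for a disk. The claim follows.
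\end{proof}

\begin{proof}[Proof of Theorem~\ref{bij}]
The permutation $\theta_i$ only depends on $\xi$, $\varphi$ and $\mu_{i+1}$. Given any mobile, the equations $\mu_i=\theta_i\omega_i\theta_i^{-1}$ can thus be solved in a unique way, from the highest level to the lowest. Moreover, $\theta_i$ maps the cycles of $\lambda_i\cup\omega_i$ onto those of $\nu_i\cup\mu_i$. This proves~(i), and~(ii) follows from Lemma~\ref{drawn}.

For~(iii), take a regular connected mobile~$\fu$, possibly marked, and signs~$\xi$. Let $\m=\Phi_\xi^{-1}(\fu)$. For a critical arc~$\alpha$, set $\eta_\alpha=+$ if its head is its first side, and $\eta_\alpha=-$ otherwise. For the other arcs, set $\eta_\alpha=\xi_\alpha$. For fixed~$\fu$, the heads at level~$i$ only depend on the signs at levels at least~$i$, and changing $\xi_\alpha$ changes the head of~$\alpha$. As there is at most one critical arc per level, the mapping $\xi\mapsto\eta$ can be inverted level by level.

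Moving a noncritical arc as in Lemma~\ref{drawn} does not affect the cyclic order of the legs of the core. Moving a critical arc reverses the cyclic order of three legs. Up to turning the vertex over, this is the same as giving a half-twist to each of these legs. Let $\fu'$ be obtained from~$\fu$ by performing these three half-twists for each critical arc~$\alpha$ with $\eta_\alpha=-$. It is a mobile with the same labeled graph as~$\fu$, and
\begin{equation}\label{samecore}
\text{the cores of $\fu'$ and $\hat\fu$ are isomorphic as labeled marked ribbon graphs.}
\end{equation}
From $(\fu',\eta)$, we recover $\fu$ and then~$\xi$. Hence $(\fu,\xi)\mapsto(\fu',\eta)$ is a permutation of the set of regular connected mobiles with signs. By~(ii) and~\eqref{samecore}, $\m$ is a pointed map of~$\cS$ if and only if $\fu'$ is unicellular on~$\cS$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
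If $h\le1/2$, the unmarked core has no vertex of degree~$3$ or more, and Theorem~\ref{bij} applies to all mobiles.

Otherwise, let $k=c+1\ge3$ and let $\Pi$ consist of two polygons labeled $0,1,\dots,k,\dots,1$. Identify each~$X_i$ with the set of the four monotone paths from~$0$ to~$k$. This set has three perfect matchings, one of which, $\lambda$, pairs the paths of each polygon.

By Euler's formula, a pointed map of type~$h$ is here a gluing with one vertex per label. This means that consecutive terms of $\lambda,\mu_1,\dots,\mu_k,\lambda$ are distinct. There are $(2^{k+1}+2(-1)^{k+1})/3$ such sequences. The gluing is orientable if and only if only one matching other than~$\lambda$ occurs. So there are $2$ orientable maps if $k$ is odd and none if $k$ is even, and there are at least $(2^{k+1}-4)/3>k$ nonorientable maps.

A unicellular mobile of type~$h$ has one white vertex per positive label. It thus consists of two green vertices joined by $k$ paths, and is obtained from the planar embedding by twisting some number~$j$ of them. If $j<k$, it has $k-j$ faces, and if $j=k$, it is orientable. So there are $k$ nonorientable unicellular mobiles and at most one orientable one.
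\end{proof}

\subsection{Distances}

The usual upper bound on distances holds whatever the orientation of the loops. We denote labels by~$\ell$.

\begin{lem}\label{dist}
Let $\m$ be a pointed bipartite map. If an interval of the contour of~$\hat\fu$ joins the white vertices $v$ and~$v'$ and has minimal label~$i$, then $d_\m(v,v')\le\ell(v)+\ell(v')-2i+2$.
\end{lem}

\begin{proof}
The downward edge of a white corner of~$\hat\fu$ ends in another white corner or at~$v^\bullet$. By iteration, each white corner defines a descending path. It suffices to show that the paths of two consecutive white corners, labeled $j$ and~$j'$, merge at a label at least $\min(j,j')-1$.

These corners are joined by the part of the boundary of a polygon that lies between two consecutive edges of~$\hat\fu$. This part has no interior local maximum, since such a corner is a whole sector and carries an edge of~$\hat\fu$. It thus consists of initial segments of the two descending paths, which merge at its bottom. If both segments had length at least~$2$, the two bottom sides would form an arc with no edge of~$\hat\fu$ at either end, which is impossible.
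\end{proof}

\section{Enumeration}\label{secenum}

From now on, we assume~\eqref{H} and $h>0$. For the sphere, Theorem~\ref{enum} is Tutte's exact formula~\cite{Tut}, and Theorem~\ref{limit} follows from~\cite{Mar22,LG07,LGP}.

We consider all the families of $n$ labeled polygons in which the $i$-th polygon has $2k_i$ sloped sides, no flat side and a distinguished arc. Labels are taken up to a global shift. By double counting, the number of their gluings that are pointed maps of~$\cS$ is
\begin{equation}\label{deco}
(N+2-c)\,|\cB_\cS(\bk)|\;\frac{\prod_jn_j!\prod_i2k_i}{4E}.
\end{equation}
After uniform rooting, a uniform such gluing is a uniform element of $\cB_\cS(\bk)$ pointed at a uniform vertex. We denote by~$\cC_c$ the set of connected mobiles with cyclomatic number~$c$ on these families.

\subsection{Label increments}

Up to a shift, there are $\binom{2k-1}k$ polygons with $k$ arcs, one of which is distinguished. In a uniform one, let $b_0=0,b_1,\dots,b_k=0$ be the successive levels of the arcs. The numbers $b_j-b_{j-1}+1$ form a uniform weak composition of~$k$ into $k$ parts. We call \emph{step} of degree~$k$ the variable~$b_J$, where $J$ is uniform in $\{1,\dots,k-1\}$. Let $g_v$ be the centered Gaussian density with variance~$v$.

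\begin{lem}\label{llt}
Let $S$ be a sum of independent steps whose degrees add up to~$\kappa$.
\begin{enumerate}[label=(\roman*)]
\item We have $\sup_x\PP(S=x)\le C\kappa^{-1/2}$.
\item If the largest degree is $o(\kappa)$, then $\sup_x|\PP(S=x)-g_{\kappa/3}(x)|=o(\kappa^{-1/2})$.
\item The largest number $\Lambda$ of arcs at the same level in a uniform polygon with $k$ arcs satisfies $\EE[\Lambda^j]\le C_jk^{j/2}$ for every $j\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
The probability that $b_j+j=x$ is proportional to $\binom{x+j-1}{j-1}\binom{2k-x-j-1}{k-j-1}$. Given~$J$, a step is therefore log-concave, centered, and of variance $v=2J(k-J)/(k+1)$. We have $\EE[v]=k/3$ and $\EE[(v/k)^{-1/2}]\le C$.

Log-concavity is preserved by convolution, and a log-concave law on~$\mathbb Z$ with variance~$V$ has atoms at most $CV^{-1/2}$~\cite{BMM}. By convexity, $(\sum v)^{-1/2}\le\kappa^{-1/2}\sum\frac k\kappa(v/k)^{-1/2}$, the sums being over the steps. This gives~(i).

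In case~(ii), Chebyshev's inequality gives $\sum v\sim\kappa/3$ in probability. Also $\EE[b_j^4]\le Ck^2$, as $|b_j|$ is bounded by the range of a simple random walk bridge of length~$2k$. Lyapunov's central limit theorem thus applies given the~$J$'s, and it implies the uniform local theorem by log-concavity~\cite{Ben}. The convexity bound shows that $(\kappa/\sum v)^{1/2}$ is bounded in $L^{3/2}$, so we may average over the~$J$'s.

Read from a uniformly chosen minimum, the polygon is the contour of a plane tree with $k$ edges, whose law has density at most~$2$ with respect to the uniform law. The variable~$\Lambda$ is the width of this tree, and~(iii) is the moment bound of~\cite{ADJ}.
\end{proof}

\subsection{Schemes}

From now on, a \emph{marked} mobile has $q\ge1$ marks and a local orientation at~$w_1$. Its \emph{scheme} is obtained from its core by erasing the unmarked vertices of degree~$2$. Each edge~$e$ of the scheme comes from a \emph{chain} of the core. We let $m_e$ be the number of green vertices inside this chain, and we call the sum~$\kappa_e$ of their degrees in the mobile its \emph{weight}.

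The scheme is \emph{cubic} if the marks are $q$ distinct leaves and all the other vertices, called \emph{nodes}, have degree~$3$. There are then $\tau=q+2c-2$ nodes. We forget the colors of the nodes. A green node is given the label of its neighbor along some prescribed chain end. We set
\[
K=\sigma^2/N,\qquad L=N/\sigma,\qquad W=2\,|\cC_0|\,N^q\,(N\sigma/a)^c .
\]
Note that $KL=\sigma$, and that $L\to\infty$ because $\sigma^2\le\Delta N$.

\begin{prop}\label{schemes}
Fix $q\ge1$. The number of marked elements of~$\cC_c$ that are irregular or have a noncubic scheme is $o(W)$. For every cubic scheme~$\s$, with any number of faces, and every bounded continuous function~$f$,
\begin{equation}\label{density}
\frac1W\sum f\bigg(\Big(\frac{m_e}L\Big)_e,\Big(\frac{\ell(v)-\ell(w_1)}a\Big)_v\bigg)\longrightarrow2^{-\tau}\int f(x,z)\,|x|\,e^{-|x|^2/2}\prod_eg_{x_e/2}(z_{e^+}-z_{e^-})\,dx\,dz .
\end{equation}
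The sum is over the marked mobiles with scheme~$\s$. In the integral, which is finite, $x_e>0$, $|x|=\sum_ex_e$, $z_{w_1}=0$, and $e^\pm$ are the ends of~$e$. Moreover, for all but $o(W)$ marked mobiles, each third of each chain~$e$ has weight $Km_e/3+o(\sigma)$.

The same statements hold with $c$ replaced by~$0$ if $q\ge2$.
\end{prop}

\begin{proof}
The number of labelings of an unlabeled mobile is $\prod_i\binom{2k_i-1}{k_i}$ times the probability that independent uniform polygons are \emph{consistent}, in the sense that the label increments add up to zero along every cycle.

\medskip\noindent\emph{Step 1. Grafting the trees.}
Fix an unlabeled core with $M$ green vertices whose degrees in the mobile add up to~$\kappa$. It has
\[
\kappa\,\frac{(E-1)!}{(N+M)!}\prod_{i\notin\text{core}}2k_i
\]
completions into an unlabeled mobile. Indeed, for each remaining green vertex, we choose the leg pointing toward the core and its twist. This vertex then offers $k_i$ slots: one for its next sibling, and one for the first child beyond each of its other legs. The core offers $\kappa$ slots. We are left with plane forests having $\kappa$ trees, $E$ vertices, and $n-M$ numbered internal vertices of prescribed degrees. By the cycle lemma, their number is $\frac\kappa E\cdot\frac{E!}{(E-n+M)!}$.

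Starting from a single green vertex, the same argument shows that there are $2^{n-1}\frac{(E-1)!}{(N+1)!}\prod_ik_i$ unlabeled trees.

Inside a chain, a green vertex of degree~$k$ can be placed in $2k(k-1)$ ways. At a node of degree~$3$, it can be placed in $k(k-1)(k-2)$ ways. Set
\[
p_i=\frac{k_i-1}N,\qquad p'_i=\frac{k_i(k_i-1)}{\sigma^2},\qquad\rho_M=\prod_{j=2}^M\frac N{N+j}.
\]
Draw the green vertices of the chains independently with law~$p$. For each node~$v$, draw one independently with law~$p'$ and let $k_v$ be its degree; with probability $2/k_v$, discard it and make the node white. Choose distinct legs uniformly at each green vertex, and choose uniform polygons. The number of marked mobiles with cubic scheme~$\s$ and chain lengths $m=(m_e)$ is then
\begin{equation}\label{exact}
2\,|\cC_0|\,N\,(K/2)^\tau\;\EE\big[\kappa\,\rho_M\,;\ \text{the green vertices are distinct and consistent}\big].
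\end{equation}
Here we used $\frac K2p'_i(1-\frac2{k_i})=\frac1N\binom{k_i-1}2$ and $\frac K2\sum_ip'_i\frac2{k_i}=1$.

\medskip\noindent\emph{Step 2. The birthday problem.}
Let $\pi_M$ be the probability that $M$ samples from~$p$ are distinct. If $M=O(L)$, then $M\max_ip_i\to0$. The Poisson approximation for the number of coincidences gives $\pi_M=\exp(-M^2\sum_ip_i^2/2)+o(1)$; see~\cite{CP}. Furthermore, $\rho_M=\exp(-M^2/2N)+o(1)$ and $\sum_ip_i^2+1/N=L^{-2}$. Hence
\begin{equation}\label{birthday}
\rho_M\pi_M\to e^{-x^2/2}\quad\text{if }M/L\to x,\qquad\text{and}\qquad\rho_M\pi_M\le Ce^{-M/(CL)}\quad\text{for all }M.
\end{equation}
The second statement follows from the first, because $\rho$ and~$\pi$ are submultiplicative.

\medskip\noindent\emph{Step 3. A bound for all schemes.}
If a mark is not alone on a leaf, move it to the end of a new empty chain. Every scheme then has $q$ leaves, and nodes of degrees $d_v\ge3$. With $\delta=\sum_v(d_v-3)$, it has $\tau-\delta$ nodes and $\tau-\delta+q+c-1$ chains. There are finitely many such schemes.

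Choose a spanning tree. At most $d_v-1$ ends of the $c$ other chains lie at~$v$. Every multigraph has an orientation in which indegrees and outdegrees differ by at most one. We may therefore assign each of these $c$ chains~$e$ to one of its ends~$v(e)$, in such a way that $v$ receives $j_v\le\lceil(d_v-1)/2\rceil\le d_v-2$ chains.

For an upper bound, we may choose the legs at a green node independently, allowing repetitions. Condition on the polygons of the nodes, on the legs at the unassigned chain ends, and on the steps along the spanning tree. The $c$ consistency conditions are then independent. By Lemma~\ref{llt}(i), the one for a chain~$e$ assigned to a green node~$v$ has probability at most
\[
\min\big(\Lambda_v/k_v,\,C\kappa_e^{-1/2}\big)\le C\big(1+\Lambda_vk_v^{-1/2}\big)(k_v+\kappa_e)^{-1/2}.
\]
We average this with Lemma~\ref{llt}(iii) and count as in Step~1. The number of marked mobiles with given scheme and chain lengths is thus at most
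\begin{equation}\label{upper}
C\,|\cC_0|\,NK^{\tau-\delta}\rho_{|m|}\;\EE\Big[\kappa\prod_vk_v^{d_v-3}\prod_{e\text{ assigned}}(k_{v(e)}+\kappa_e)^{-1/2}\,;\ \text{distinct chain vertices}\Big].
\end{equation}
In this formula, all the nodes are drawn with law~$p'$ and kept. White nodes are accounted for, since the factor $k^{d_v-2}\prod_{v(e)=v}(k+\kappa_e)^{-1/2}$ of a node, under the law~$p$, increases with~$k$, and a white node contributes at most a constant times its value at $k=1$.

At each node with $j_v\ge1$, we keep one factor $(k_v+\kappa_e)^{-1/2}$. The remaining factors of any node are at most $(\Delta\sigma)^{(d_v-3)/2}\sigma^{-(j_v-1)_+/2}$, because $k_v\le\Delta\le\sigma$ and $j_v-1\le d_v-3$. Since $p'$ is the size-biased version of~$p$, exchangeability gives
\[
\EE\big[(k_v+\kappa_e)^{-1}\big]=\frac1{K(m_e+1)}=\frac1\sigma\cdot\frac L{m_e+1},
\]
and the factors that we kept are independent. Finally, $\EE[\kappa^4]\le C(K|m|+\Delta)^4$. By H\"older's inequality with exponents $2$, $4$, $4$, and by~\eqref{birthday}, the quantity~\eqref{upper} is at most
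\[
C\,|\cC_0|\,NK^{\tau-\delta}\sigma^{1-c/2}(\Delta\sigma)^{\delta/2}\,e^{-|m|/(CL)}\prod_e\Big(1+\frac L{m_e+1}\Big)^{1/2}.
\]
The sum of this bound over~$m$ is at most $CW(\Delta/\sigma)^{\delta/2}$.

By~\eqref{H}, the schemes with $\delta>0$ are negligible. For $\delta=0$, the terms in which some $m_e/L$ lies outside $[\eps,1/\eps]$ contribute at most $C\sqrt\eps\,W$ for large~$n$; this includes the added empty chains. Within this range, the same use of H\"older's inequality shows that any event of probability $o(1)$ concerning the drawn vertices contributes~$o(W)$.

\medskip\noindent\emph{Step 4. The limit.}
Suppose that $m_e/L\to x_e>0$ in~\eqref{exact}. The variable $\kappa_e$ has mean $Km_e$ and variance at most $\Delta Km_e$. By Step~3, we may assume that $\kappa_e\sim x_e\sigma$, that the analogous estimate holds on each third of each chain, and hence that $\kappa\sim|x|\sigma$. The vertex drawn for a node coincides with another drawn vertex with probability $o(1)$. By~\eqref{birthday}, distinctness and $\rho_M$ thus produce the factor $e^{-|x|^2/2}$.

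The label increments at the nodes have variance $O(\Delta)=o(a^2)$. Condition on them and on the increments along the spanning tree, and apply Lemma~\ref{llt}(ii) to the $c$ other chains. The conditional probability of consistency is $a^{-c}$ times the product of the corresponding Gaussian densities, up to a uniform error $o(a^{-c})$. The central limit theorem for the chains of the spanning tree provides the other densities. As $N\sigma K^\tau L^{\tau+q+c-1}=N^{q+c}\sigma^c$, summing over~$m$ gives~\eqref{density}.

The limit has a density, whichever neighbors are used to label the green nodes. So, for all but $o(W)$ mobiles, the core neighbors of distinct green nodes have distinct labels. Such a mobile with a cubic scheme is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{enum}]
Take $q=1$. For each~$\xi$, the mapping $\Phi_\xi$ injects the pointed maps of~$\cS$ into~$\cC_c$. By Proposition~\ref{schemes}, the irregular objects are thus negligible on both sides of Theorem~\ref{bij}(iii). Sum~\eqref{density} over the cubic schemes that are unicellular on~$\cS$. We find that~\eqref{deco} equals $(C_\cS+o(1))\,|\cC_0|\,(N\sigma^{1/2})^c$, where $C_\cS$ depends only on~$\cS$.

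For the sphere, \eqref{deco} equals $|\cC_0|$. The ratio of $|\cB_\cS(\bk)|$ to its planar counterpart is therefore $(C_\cS+o(1))(N\sigma^{1/2})^c$. For quadrangulations, $N=n$ and $\sigma^2=2n$, and the planar constant is $2/\sqrt\pi$. This identifies $C_\cS=2^{-c/4}t_\cS\sqrt\pi/2$. We conclude with Tutte's formula.
\end{proof}

Let now $(\m,\xi)$ be uniform, with $\m$ a pointed map of~$\cS$, and mark its drawn mobile~$\hat\fu$ uniformly. The above proof and~\eqref{samecore} have two consequences.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} An event that only depends on the labeled marked graph is at most $C$ times as likely for~$\hat\fu$ as for a uniform marked element of~$\cC_c$, where $C$ does not depend on~$q$.
\item\label{T2} The scheme of~$\hat\fu$, with its rescaled lengths and labels, converges in law. The limit is given by the right-hand side of~\eqref{density}, restricted to the schemes that are unicellular on~$\cS$ and normalized.
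\end{enumerate}

\section{Convergence of the labels}\label{seclab}

\subsection{Oscillations}

In a marked mobile with a cubic scheme, the \emph{block} of a chain is the set of white vertices that lie on the chain, ends included, or are adjacent to it, or lie in a tree grafted on it. The blocks of two chains with a common end intersect. Let $\osc_q$ be the largest label difference within a block, divided by~$a$. We set $\osc_q=\infty$ if the scheme is not cubic. This quantity does not depend on the ribbon structure.

\begin{lem}\label{osc}
For a uniform marked element of~$\cC_c$, and hence for~$\hat\fu$ by~\ref{T1}, we have $\lim_{q\to\infty}\limsup_{n\to\infty}\PP(\osc_q>\beta)=0$ for every $\beta>0$.
\end{lem}

\begin{proof}
\emph{Trees.} We start with~$\cC_0$. The labeled graph then has the law of that of a uniform plane mobile of~\cite{BDG}, and we use this plane embedding. Marzouk~\cite{Mar22} proved that the labels of its $E$ white corners, read in contour order, parametrized by $[0,1]$ and divided by $\sigma^{1/2}$, form a tight family of continuous processes. (His statement concerns the associated one-type tree, which has the same label process~\cite[Section~2]{Mar18}.)

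Cut the contour at all the corners of the marked vertices. Since green vertices are not leaves, any $j$ consecutive white corners belong to at least $j/2$ vertices. For large~$q$, the resulting intervals are thus all short with high probability, and the labels vary little along each.

The white vertices of a chain are all visited in one interval. Any other vertex of its block is linked to one of them by at most two intervals. So $a\osc_q$ is at most five times the largest label range of an interval. This proves the lemma for trees.

\medskip\noindent\emph{Opening the cycles.} Fix $\eps>0$, and let $\s_1$ be the scheme for the single mark~$w_1$. Call a marked element of~$\cC_c$ \emph{good} if its scheme and~$\s_1$ are cubic, and if each chain of~$\s_1$ has at least $\eps L$ green vertices and has first and last thirds of weight at least~$\eps\sigma$. By Proposition~\ref{schemes}, the asymptotic proportion of mobiles that are not good tends to~$0$ with~$\eps$, uniformly in~$q$.

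In a good mobile, take $c$ chains of~$\s_1$ whose removal leaves a spanning tree. In the middle third of each, split a white vertex in two, each of its two core edges keeping the trees of the corner that follows it. We obtain a tree~$T$ with $2c$ additional marks $x_j$, $y_j$, which satisfy $\ell(x_j)=\ell(y_j)$. There are at least $(\eps L/4)^c$ ways to proceed, and each marked tree arises in at most $4^c$ ways. Call \emph{$x$-chains} and \emph{$y$-chains} the parts of the cut chains that end at the~$x_j$ and at the~$y_j$. They are the pendant chains of these marks in the subtree spanned by $w_1$ and the additional marks.

Suppose that the mobile satisfies $\osc_q>\beta$. If the scheme of~$T$ is cubic, then each block of the mobile is a connected union of at most $c+1$ blocks of~$T$. So two vertices of one block of~$T$ have labels differing by more than $\beta a/(c+1)$. The path between them meets the inner green vertices of at most one of the $2c$ chains just defined. Hence $T\in A_x\cup A_y$, where $A_x$ is the set of marked trees such that
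\begin{itemize}
\item the $x_j$ end $c$ distinct pendant chains as above, each of weight at least $\eps\sigma$;
\item either the scheme is not cubic, or there is a path as above that avoids the inner green vertices of the $x$-chains,
\end{itemize}
and $A_y$ is defined symmetrically.

For a uniform marked tree, the event~$A_x$ is unaffected if we resample the polygons along the $x$-chains and the numbering of their legs. By Lemma~\ref{llt}(i), the equalities $\ell(x_j)=\ell(y_j)$ then have conditional probability at most $C(\eps\sigma)^{-c/2}$. The same holds for~$A_y$. The number of good mobiles with $\osc_q>\beta$ is therefore at most
\[
C_\eps\,(L\sigma^{1/2})^{-c}\,|\cC_0|\,(N+1)^{q+2c}\;\PP_{\cC_0}\big(\osc_{q+2c}>\beta/(c+1)\big).
\]
Since $N^2/(L\sigma^{1/2})=N\sigma^{1/2}$, the prefactor has the order of the total number of marked mobiles, with a constant that is asymptotically independent of~$q$. The result follows from the case of trees.
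\end{proof}

\subsection{The contour of the drawn mobile}

We parametrize the white corners of~$\hat\fu$, in contour order, by the circle $\TT=\mathbb R/\mathbb Z$. All white vertices receive the same total time, shared equally among their corners. The origin and the direction are chosen uniformly. Let $Z_n(t)$ be the label at time~$t$ minus the label at time~$0$, and let $d_n(s,t)$ be the distance in~$\m$ between the vertices visited at times $s$ and~$t$, both divided by~$a$.

Let $U_1=0$ and let $U_2,U_3,\dots$ be independent uniform times. The vertices $w_1,w_2,\dots$ visited at these times are independent and uniform. We orient~$w_1$ as the contour, and we denote by~$\s_q$ the scheme of~$\hat\fu$ for the first $q$ marks.

\begin{prop}\label{coding}
The triple $\cZ_n=(Z_n,(U_j)_j,(\s_q)_q)$ converges in distribution, for the product of the uniform, usual and discrete topologies. The law of the limit $\cZ=(Z,(U_j)_j,(\s_q)_q)$ depends only on~$\cS$. Almost surely, $Z$ is continuous and all the~$\s_q$ are cubic.
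\end{prop}

\begin{proof}
By~\ref{T2}, $(\s_q,Z_n(U_1),\dots,Z_n(U_q))$ has a limit depending only on~$\cS$ for every~$q$. The leaves of~$\s_q$ appear along its contour in the same order as the~$U_j$. By the law of large numbers, the schemes thus determine the~$U_j$ in any limit. As the~$U_j$ are dense, it only remains to prove that $Z_n$ is asymptotically equicontinuous in probability.

Let $q<q'$ and $r\ge1$, and set $b=2q+3c$, which bounds the number of chains of~$\s_q$. The scheme $\s_{q'}$ is obtained by grafting trees along these chains. Moving one such tree to the other side of its chain does not change the density~\eqref{density}. In the limit, the sides on which the trees lie are thus independent and uniform. Outside an event of probability at most $b\,2^{1-r}+o(1)$, every chain of~$\s_q$ having a side without such a tree is therefore made of at most $r$ chains of~$\s_{q'}$.

Between two consecutive points of $\{U_1,\dots,U_{q'}\}$, the contour runs along parts of at most two sides of chains of~$\s_q$, and along at most $2b$ whole sides without such a tree. On this interval, the range of~$Z_n$ is then at most
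\[
2\osc_q+\,2br\osc_{q'}.
\]
By Lemma~\ref{osc}, this is small with high probability if we choose $q$, then~$r$, then~$q'$ large. The law of the lengths of the $q'$ intervals does not depend on~$n$, and the claim follows.
\end{proof}

Set
\[
d_Z(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\Big).
\]
The points $U_1,\dots,U_q$ cut~$\TT$ into closed intervals, which correspond to the portions of the contour of~$\s_q$ between consecutive leaves. Two intervals \emph{touch} if these portions have a common vertex. We write $s\approx t$ if, for every~$q$, the times $s$ and~$t$ lie in touching intervals.

\begin{defi}[Brownian surface]
Let $D^*$ be the largest pseudometric on~$\TT$ that is bounded by~$d_Z$ and vanishes on the pairs $s\approx t$. We define $\mathbf X_\cS$ as the quotient $\TT/\{D^*=0\}$, with the metric~$D^*$ and the image of the Lebesgue measure.
\end{defi}

By Lemma~\ref{dist}, we have $d_n\le d_{Z_n}+2/a$. Every subsequence thus has a further subsequence along which $(\cZ_n,d_n)$ converges in law to some $(\cZ,D)$, the convergence of~$d_n$ being uniform and $D$ being a continuous pseudometric. In a cubic scheme, two portions with a common vertex have a common edge. Two touching intervals therefore visit a common white vertex of~$\hat\fu$. Letting $q\to\infty$, we see that $D$ vanishes on~$\approx$. Hence
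\begin{equation}\label{DleD}
|Z_s-Z_t|\le D(s,t)\le D^*(s,t).
\end{equation}

\section{Convergence of the maps}\label{secmaps}

We have to show that $D=D^*$. The main case is that of quadrangulations, to which Sections~\ref{secplanar} to~\ref{secident} are devoted.

\begin{prop}\label{quad}
If all the $k_i$ are equal to~$2$, then $D=D^*$ almost surely. Moreover, $\mathbf X_\cS$ is almost surely homeomorphic to~$\cS$ and of Hausdorff dimension~$4$.
\end{prop}

\subsection{Quadrangulations and the Brownian sphere}\label{secplanar}

After erasing its green vertices, $\hat\fu$ becomes a unicellular map~$\fu$ with $n$ edges, whose labels vary by at most~$1$ along each edge. The \emph{corner cycle} of a corner labeled~$i$ is the boundary component, through this corner, of the ribbon graph induced by the vertices with label at least~$i$. Given an orientation of each corner cycle, join each corner to the first corner with smaller label along the contour of~$\fu$, in the direction of its cycle. Join the corners with minimal label to~$v^\bullet$.

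By~\cite[Appendix~A]{Bet}, on every surface, this construction inverts the drawing of the mobile of a pointed bipartite quadrangulation with oriented level loops. The corner cycles correspond to the level loops, apart from loops whose orientation plays no role. Uniform signs orient the level loops independently and uniformly. Consequently, \emph{$\fu$ is uniform, and $\m$ is obtained from it by orienting the corner cycles independently and uniformly.}

We need some facts about the planar case. Let $T$ be a large uniform plane tree with such labels and with two uniform marked corners. Let $P^+$ be the quadrangulation obtained by orienting all its cycles clockwise.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} After rescaling, the contour function of~$T$, its labels and the distances of~$P^+$ jointly converge to a Brownian excursion, the head~$Z^T$ of the Brownian snake, and a pseudometric~$D_T$. Two times are in the same \emph{tree class} if they code the same point of the limiting tree, and in the same \emph{label class} if $d_{Z^T}$ vanishes between them. Then $D_T$ is the largest pseudometric bounded by $d_{Z^T}$ that vanishes on tree classes~\cite{LG13,Mie}.
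\item\label{B2} We have $D_T(s,t)=0$ if and only if $s$ and~$t$ are in the same tree class or in the same label class. Nonempty open subsets of the quotient have dimension~$4$~\cite{LG07}.
\item\label{B3} The local minima of $Z^T$ are distinct, all classes have at most three points, and no time has two nontrivial classes~\cite[Lemmas~3.1 and~3.2]{LGP}. In particular, a one-sided local minimum of~$Z^T$ has a trivial tree class.
\end{enumerate}
We call \emph{spine} the path between the two marks. In the limit, its ends are leaves and the labels along it form a Brownian motion. Hence these labels have a unique minimum, and the marked times are not one-sided local minima of~$Z^T$.

\begin{lem}\label{anyori}
Let $P$ be built from~$T$ with independent uniform orientations. The rescaled distances of $P$ and~$P^+$ differ by $o(1)$, uniformly and in probability.
\end{lem}

\begin{proof}
By Lemma~\ref{dist} and~\ref{B1}, the distances of~$P$ are tight and every joint subsequential limit~$D'$ satisfies $D'\le D_T$. Both $P$ and~$P^+$ are uniform quadrangulations, and in both of them the corners of~$T$ are in bijection with the edges. Thus $D'$ and~$D_T$, evaluated at two independent uniform times, have the same law. They are therefore equal almost everywhere, hence everywhere by continuity.
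\end{proof}

\subsection{Cutting into plane trees}

Cut each chain of~$\s_1$ at a middle vertex. These vertices and those of~$\s_1$ are the \emph{cut vertices}. Allot the tree grafted in each corner of the core to the edge that follows it in the contour. A half-chain, with the trees allotted to its edges, is a plane tree~$T$ with two marked corners. We call it a \emph{piece}; its spine is the half-chain. The contour of~$T$ consists of two intervals of the contour of~$\fu$, possibly reversed, which we call its \emph{flanks}.

\begin{lem}\label{contig}
For every $\eps>0$, there are a constant~$C$ and, for large~$n$, an event of probability at least $1-\eps$ on which the following holds. Each piece has at least $n/C$ edges, and its law is bounded by $C$ times that of a uniform labeled tree with two marked corners and with a uniform number of edges in $[n/C,n]$.
\end{lem}

\begin{proof}
By~\ref{T2}, we may assume that $\s_1$ is cubic and that its $3c-1$ chains have lengths of order~$\sqrt n$. Given the core, the grafted trees form a uniform forest, coded by a first-passage bridge of the simple random walk. By the convergence of this bridge to its Brownian analog, we may also assume that every piece has at least $n/C$ edges.

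Each marked map with a cubic scheme has probability $O(12^{-n}n^{3/2-5c/4})$, by~\cite{BC}. Let us count those in which a given piece is a given tree with $j$ edges. There are $O(n^{(3c-2)/2})$ choices for the chain lengths. The number of forests with $r$ trees and $l$ edges is $\frac r{2l+r}\binom{2l+r}l\le Cr\,l^{-3/2}2^{2l+r}$, so there are $O(4^{n-j}/n)$ choices for the other grafted trees. Finally, there are $O(3^{n-j}n^{-c/4})$ choices for the other labels, as the $c$ consistency conditions may be imposed on $c$ other half-chains.

The given tree thus has probability $O(12^{-j}n^{-1/2})$. This is the claim, since the number of labeled trees with $j$ edges and two marked corners is of order $12^jj^{-1/2}$.
\end{proof}

All the statements of Section~\ref{secplanar} about plane trees therefore apply to the pieces, up to Brownian scaling. Our time parametrization differs uniformly by $o(1)$ from the one by corners. Indeed, the size of the core and the heights of the grafted trees are of order~$\sqrt n$. After $j$ steps of the contour, $j/2+O(\sqrt n)$ vertices have thus been entirely explored, and $O(\sqrt n)$ only partly.

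We next couple the orientations. Let $T$ be a piece and let $\cO\subset\TT$ be a finite union of open intervals with rational ends. We call~$\cO$ \emph{faithful} if its corners are unmarked corners of~$T$, and if any two of them have the same corner cycle in~$\fu$ exactly when they do in~$T$, with the same relative direction.

If $\cO$ is faithful, we orient the cycles in~$T$ of its corners so that these corners point in the same direction as in~$\fu$, and we orient the other cycles of~$T$ by independent coin tosses. If $\cO$ is not faithful, we use coin tosses for all cycles. Let $P^\cO$ be the resulting planar quadrangulation. Given~$\fu$, the orientations are independent and uniform in both cases, so Lemma~\ref{anyori} applies to~$P^\cO$.

By a further extraction and Skorokhod's theorem, we assume that all these countably many objects converge almost surely, together with $(\cZ_n,d_n)$. In particular, the distances of every~$P^\cO$ converge to~$D_T$.

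\subsection{Identifying the limit}\label{secident}

In the limit, $\TT$ is divided into finitely many flanks. We write $s\mathrel Rt$ if $s$ and~$t$ are in the same tree class of a piece, or are ends of flanks at the same cut vertex. Since the marks are leaves, $R$ is a closed equivalence relation. It contains every limit of pairs of corners incident to a common vertex.

Such a limit pair satisfies $s\approx t$, because the two corners have the same projection on every core. Moreover, each $R$-class is connected by such limit pairs, as one sees by approximating an excursion of the contour function by discrete excursions. Hence $D^*$ vanishes on~$R$. By~\ref{B3} and the remark following it, the union of~$R$ and $\{d_Z=0\}$ is an equivalence relation.

For each flank and each of its ends, consider the set of times~$t$ in the flank such that $Z\ge Z_t$ between $t$ and this end. We call these compact sets the \emph{seams} and denote their union by~$\Gamma$. For $s$ and~$t$ in the same seam, we have $d_Z(s,t)=|Z_s-Z_t|$. By~\eqref{DleD},
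\begin{equation}\label{seam}
D(s,t)=D^*(s,t)=|Z_s-Z_t|\qquad\text{on each seam.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{quad}]
\emph{Step 1. We have $D(s,t)=0$ if and only if $s\mathrel Rt$ or $d_Z(s,t)=0$.}
Only the direct implication needs a proof. If $D(s,t)=0$, some corners converging to $s$ and~$t$ are joined in~$\m$ by a path of length $o(a)$. Write it as a sequence of corners in which two consecutive terms have the same vertex, or are the ends of an edge of~$\m$, or are both joined to~$v^\bullet$. Any limit of such a move belongs to~$R$ or to $\{d_Z=0\}$.

Call \emph{special} the discrete analogs of the seams, as well as the set of corners of each cut vertex. Whenever the sequence enters a special set, jump to its last visit of this set. The number of jumps is bounded. As the labels along the path vary by $o(a)$, any limit of a jump also belongs to~$R$ or to $\{d_Z=0\}$.

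Between two jumps, there is either a single move, or a stretch in which every move has a nonspecial end. If the contour interval spanned by an edge of~$\m$ reaches the end of a flank, then both ends of this edge are special. So are the corners joined to~$v^\bullet$. A stretch therefore stays in one piece~$T$, and each of its edges spans an interval of the contour of~$T$. By Lemma~\ref{dist}, the ends of such an edge are at distance at most~$3$ in~$P^+$.

The stretch thus has diameter $o(a)$ in~$P^+$. Along a subsequence, its times accumulate on a single class of $\{D_T=0\}$, which is finite by~\ref{B2} and~\ref{B3}. It passes from the vicinity of one point of this class to that of another by single moves. Altogether, $s$ and~$t$ are linked by finitely many pairs of $R\cup\{d_Z=0\}$, and this relation is transitive.

\medskip\noindent\emph{Step 2. Faithful neighborhoods.}
Call \emph{exceptional} the finitely many times that code the point with minimal label of a spine. Let $p\notin\Gamma$ be a nonexceptional time of a piece~$T$, and let $[p]$ be its class for $\{D_T=0\}$.

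An interval starting from~$p$ on which $Z\ge Z_p$ cannot reach the end of a flank. The label class of~$p$ is thus the same in~$T$ and in~$\TT$; it lies in one flank and avoids~$\Gamma$. The tree class of~$p$ also avoids~$\Gamma$, by~\ref{B3}. Hence $[p]$ avoids~$\Gamma$ and, by Step~1, it is also the class of~$p$ for $\{D=0\}$.

We claim that every small enough neighborhood~$\cO$ of~$[p]$ is faithful for large~$n$. Consider the components of the subforest of~$T$ induced by the labels at least~$i$. If a component contains no end of the spine, its contour is also a boundary component in~$\fu$. Call the other components \emph{open}. It suffices to prove the following: two corners of~$\cO$ labeled~$i$ that lie in open components are joined by a portion of a cycle of~$T$ that avoids the marked corners. Indeed, such a portion is also part of a cycle of~$\fu$.

Suppose first that $p$ does not code a point of the spine. By~\ref{B3}, no point of~$[p]$ does, and we may assume that $\cO$ lies in one flank. If the two corners are in the same component, the portion of its contour between them in this flank will do. Otherwise, a vertex of the spine with label less than~$i$ is visited between them. If this happened for arbitrarily small~$\cO$ and arbitrarily large~$n$, we would find $s<r<t$ in the flank such that $s,t\in[p]$, the time~$r$ codes a point of the spine, and $Z_r\le Z_p$. If $[p]$ is a tree class, this is impossible, because $[s,t]$ codes a subtree disjoint from the spine. If $[p]$ is a label class, then $r$ is a local minimum of~$Z$, which contradicts~\ref{B3}.

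Suppose now that $p$ codes a point of the spine. As $p$ is not exceptional, $Z_p$ exceeds the minimal label of the spine. For small~$\cO$ and large~$n$, the corners of~$\cO$ are then separated from one end of the spine by a vertex whose label is smaller than all of theirs. At each level, they meet at most one open component, and its contour contains only one marked corner. The claim follows.

\medskip\noindent\emph{Step 3. Equality of the metrics.}
Keep the notation of Step~2, with the closure of~$\cO$ disjoint from~$\Gamma$. Let $s$ and~$t$ be close to~$[p]$. By compactness, $p$ is at positive $D$-distance from $\TT\setminus\cO$. For large~$n$, a geodesic of~$\m$ between the vertices visited at times $s$ and~$t$ thus only uses corners of~$\cO$. These corners are not special and point in the same direction in~$\m$ and in~$P^\cO$, so they have the same downward edge in both maps. This gives $D_T(s,t)\le D(s,t)$.

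By~\ref{B1}, $D_T(s,t)$ is the infimum of $\sum_jd_{Z^T}(s_j,t_j)$ over the sequences from $s$ to~$t$ in which $t_j$ and $s_{j+1}$ are in the same tree class. A nearly optimal sequence stays $D_T$-close to~$p$. If the interval realizing $d_{Z^T}(s_j,t_j)$ contained a marked time, its minimum would be attained at a point of~$\Gamma$ within $D_T$-distance $d_{Z^T}(s_j,t_j)$ of~$s_j$. This is excluded, since $p$ is at positive $D_T$-distance from the seams of~$T$. All these intervals therefore lie in flanks, so that $D^*(s,t)\le D_T(s,t)$. With~\eqref{DleD}, we obtain
\begin{equation}\label{chart}
D=D_T=D^*\qquad\text{in a neighborhood of }[p].
\end{equation}

Let $X=\TT/\{D=0\}$. It is a geodesic space for~$D$, being a limit of rescaled graphs. By Step~1, $D^*$ is a well-defined continuous function on~$X^2$. Let $F_1,\dots,F_r$ be the images in~$X$ of the seams and of the exceptional times. By~\eqref{seam}, $D=D^*$ on each~$F_j$, and by~\eqref{chart}, $D=D^*$ near every point outside their union.

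We show that $D^*\le D$ between the ends of a $D$-geodesic, by induction on the number of sets~$F_j$ that it meets. If it meets none, we subdivide it finely. Otherwise, let $F_j$ be a set that it meets, and cut the geodesic at its first and last visits of~$F_j$. The inequality holds for the middle part. It holds for the other two parts by induction, after shortening them slightly, and by continuity. Hence $D=D^*$.

The sets~$F_j$ have dimension at most~$1$, so~\eqref{chart} and~\ref{B2} show that $X$ has dimension~$4$.

\medskip\noindent\emph{Step 4. Topology.}
We realize~$\cS$ by gluing a disk to the ribbon graph~$\s_1$ along the circle~$\TT$, and we partition both parts.

For the disk, take $\{re^{2\pi it}:0\le r\le1+Z_t-\min Z\}$. Partition it into the closed unit disk and the components of its intersections with the circles $\{|z|=r\}$, $r>1$. The traces of these sets on the boundary are the classes of $\{d_Z=0\}$.

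For each piece, start the limiting contour function at one marked time and insert a plateau at the other. The region under its graph is a disk, bounded by the two flanks, the base and the plateau. Partition it into maximal horizontal segments. At a cut vertex of degree $d\in\{1,2,3\}$ in the core, attach a $d$-gon along the corresponding bases and plateaus, as prescribed by~$\s_1$, and make it a single class. We obtain the ribbon graph~$\s_1$, with a partition whose traces on the boundary are the $R$-classes.

A time whose class in the first disk is not a point is a one-sided local minimum of~$Z$. Its class in the ribbon graph is then a point. The two partitions thus combine into a closed equivalence relation on~$\cS$ whose classes are points, arcs and closed disks. By the extension of Moore's theorem to closed surfaces~\cite{RS}, the quotient by such a relation is homeomorphic to~$\cS$. Every class meets~$\TT$, so this quotient is~$X$ by Step~1.
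\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{limit}]
Consider any degree sequences satisfying~\eqref{H} and any subsequential limit $(\cZ,D)$. The vertex~$v^\bullet$ is uniform given the map. The laws of $d_\m(w_2,w_3)$ and $d_\m(w_2,v^\bullet)$ thus differ by $o(1)$ in total variation. Since the labels give the distances to~$v^\bullet$,
\begin{equation}\label{reroot}
D(U_2,U_3)\ \text{ has the same law as }\ Z(U_2)-\min Z.
\end{equation}
For quadrangulations, Proposition~\ref{quad} shows that~\eqref{reroot} holds with $D^*$ in place of~$D$. This is a property of the law of~$\cZ$ alone, and this law does not depend on the degrees, by Proposition~\ref{coding}.

In general, $D(U_2,U_3)$ and $D^*(U_2,U_3)$ therefore have the same law, and they are almost surely equal by~\eqref{DleD}. The same holds for every pair $(U_i,U_j)$ with $i,j\ge2$. By density and continuity, $D=D^*$.

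Thus $d_n$ converges in law to~$D^*$ for the uniform topology. The contour maps the Lebesgue measure to the uniform measure on the vertices other than~$v^\bullet$, so the Gromov--Hausdorff--Prokhorov convergence follows. The properties of $\mathbf X_\cS$ are given by Proposition~\ref{quad}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AA} L.~Addario-Berry and M.~Albenque. Convergence of non-bipartite maps via symmetrization of labeled trees. \emph{Ann. H. Lebesgue} 4 (2021).

\bibitem{ADJ} L.~Addario-Berry, L.~Devroye and S.~Janson. Sub-Gaussian tail bounds for the width and height of conditioned Galton--Watson trees. \emph{Ann. Probab.} 41 (2013).

\bibitem{Ben} E.~A. Bender. Central and local limit theorems applied to asymptotic enumeration. \emph{J. Combin. Theory Ser. A} 15 (1973).

\bibitem{BC} E.~A. Bender and E.~R. Canfield. The asymptotic number of rooted maps on a surface. \emph{J. Combin. Theory Ser. A} 43 (1986).

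\bibitem{Bet} J.~Bettinelli. A bijection for nonorientable general maps. arXiv:1512.02208.

\bibitem{BJM} J.~Bettinelli, E.~Jacob and G.~Miermont. The scaling limit of uniform random plane maps, via the Ambj{\o}rn--Budd bijection. \emph{Electron. J. Probab.} 19 (2014).

\bibitem{BM} J.~Bettinelli and G.~Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511.

\bibitem{BMM} S.~G. Bobkov, A.~Marsiglietti and J.~Melbourne. Concentration functions and entropy bounds for discrete log-concave distributions. \emph{Combin. Probab. Comput.} 31 (2022).

\bibitem{BDG} J.~Bouttier, P.~Di~Francesco and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} 11 (2004).

\bibitem{BFG} J.~Bouttier, \'E.~Fusy and E.~Guitter. On the two-point function of general planar maps and hypermaps. \emph{Ann. Inst. Henri Poincar\'e D} 1 (2014).

\bibitem{CP} M.~Camarri and J.~Pitman. Limit distributions and random trees derived from the birthday problem with unequal probabilities. \emph{Electron. J. Probab.} 5 (2000).

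\bibitem{Cha} G.~Chapuy. Asymptotic enumeration of constellations and related families of maps on orientable surfaces. \emph{Combin. Probab. Comput.} 18 (2009).

\bibitem{CD} G.~Chapuy and M.~Do{\l}\k{e}ga. A bijection for rooted maps on general surfaces. \emph{J. Combin. Theory Ser. A} 145 (2017).

\bibitem{CMS} G.~Chapuy, M.~Marcus and G.~Schaeffer. A bijection for rooted maps on orientable surfaces. \emph{SIAM J. Discrete Math.} 23 (2009).

\bibitem{DL} M.~Do{\l}\k{e}ga and M.~Lepoutre. Blossoming bijection for bipartite pointed maps and parametric rationality of general maps of any surface. arXiv:2002.07238.

\bibitem{Gao} Z.~Gao. The number of degree restricted maps on general surfaces. \emph{Discrete Math.} 123 (1993).

\bibitem{LG07} J.-F. Le~Gall. The topological structure of scaling limits of large planar maps. \emph{Invent. Math.} 169 (2007).

\bibitem{LG13} J.-F. Le~Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41 (2013).

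\bibitem{LGP} J.-F. Le~Gall and F.~Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. \emph{Geom. Funct. Anal.} 18 (2008).

\bibitem{Mar18} C.~Marzouk. Scaling limits of random bipartite planar maps with a prescribed degree sequence. \emph{Random Structures Algorithms} 53 (2018).

\bibitem{Mar22} C.~Marzouk. On scaling limits of random trees and maps with a prescribed degree sequence. \emph{Ann. H. Lebesgue} 5 (2022); arXiv:1903.06138.

\bibitem{Mie} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210 (2013).

\bibitem{RS} J.~H. Roberts and N.~E. Steenrod. Monotone transformations of two-dimensional manifolds. \emph{Ann. of Math.} 39 (1938).

\bibitem{Tut} W.~T. Tutte. A census of slicings. \emph{Canad. J. Math.} 14 (1962).

\end{thebibliography}

\end{document}
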